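\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def \rr {\mathbb{R}}
\def \eps {\varepsilon}
\def \YM {\mathcal{Y}}
\def \su {\mathfrak{su}(2)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cs}{cs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}


\title[Instantons bubbling off anti-instantons]{Examples of instantons bubbling off anti-instantons for the Yang--Mills equation on closed four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
There are strong obstructions to the splitting of a sequence of Yang--Mills connections into an anti-self-dual limit and self-dual bubbles. We prove that this splitting nevertheless occurs, with structure group $SU(2)$, on every closed oriented four-manifold and for a $C^0$-dense set of smooth metrics. The metric does not vary along the sequence.
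\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Let $(M,g)$ be a closed, connected, oriented Riemannian four-manifold, and let $P\to M$ be a principal bundle with group $SU(2)$ or $SO(3)$. We consider sequences $(D_j)_j$ of connections on $P$ which solve the Yang--Mills equation
\begin{equation}\label{eq:YM}
d_{D}^*F_{D}=0\ \hbox{ in }M
\end{equation}
and have bounded energy $\YM_g(D):=\int_M|F_D|^2\,dv_g$. A connection is an instanton if $F^-=0$ and an anti-instanton if $F^+=0$. Both kinds solve \eqref{eq:YM}. Norms are chosen so that the standard instanton on $\rr^4$ has energy $8\pi^2$. By Uhlenbeck \cite{U1,U2}, up to a subsequence and to gauge transformations, $(D_j)_j$ converges away from finitely many points to a solution $A$ on a possibly different bundle. At these points, energy is lost in bubbles.

\medskip\noindent We say that \emph{$N$ instantons bubble off the anti-instanton $A$} if the limit $A$ is a non-flat anti-instanton and there are distinct points $\xi_1,\dots,\xi_N$ such that
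\begin{equation}\label{eq:bubbling}
|F^-_{D_j}|\to|F_A|\ \hbox{ in }L^2(M)\quad\hbox{and}\quad|F^+_{D_j}|^2\,dv_g\rightharpoonup8\pi^2\sum_{i=1}^N\delta_{\xi_i}.
\end{equation}

\medskip\noindent When the limit and the bubbles have the same duality, bubbling sequences are provided by the gluing theory of Taubes \cite{T82,T84}. Yin \cite{Yin} asked which limits and bubbles can occur together in general, and found that opposite dualities are obstructed. The curvatures of the limit and of the bubble must satisfy balancing conditions, and on the round sphere these forbid a standard instanton to bubble off a standard anti-instanton. Gauvrit \cite{Gauvrit} obtained such conditions for arbitrary metrics. Waldron--Yin \cite{WY} found a further obstruction, coming from the deformations of the limit, and deduced gap and discreteness theorems on the round sphere. On the existence side, solutions to \eqref{eq:YM} that are neither instantons nor anti-instantons go back to Sibner--Sibner--Uhlenbeck \cite{SSU}. Wang \cite{Wang} glued instantons to anti-instantons on $\mathbb S^2\times\mathbb S^2$ and $\mathbb S^1\times\mathbb S^3$, but his solutions concentrate only as their energy tends to infinity.

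\medskip\noindent These works leave open whether \eqref{eq:bubbling} can happen at all. We prove that it does, on every $M$. An anti-instanton $A$ with adjoint bundle $E$ is \emph{regular} if $d_A^+:\Omega^1(E)\to\Omega^+(E)$ is onto. We call it \emph{full} if $F_A(x)\in\Lambda^-_x\otimes E_x$ has rank three at some point $x$. We let $H^1_A:=\ker d_A^+/\operatorname{im}d_A$.

\begin{theorem}\label{th:main}
Let $g_0$ be a smooth metric on $M$, let $A_0$ be a full regular anti-instanton for $g_0$ on an $SU(2)$- or $SO(3)$-bundle $P_0$, and let $N:=1+\dim H^1_{A_0}$. Then, arbitrarily close to $g_0$ in $C^0(M)$, there exists a smooth metric $g$ with the following property. There exist a full regular anti-instanton $A$ for $g$ on $P_0$, a bundle $P$ with the same group, and smooth solutions $(D_j)_j$ to \eqref{eq:YM} on $P$ for the metric $g$, along which $N$ instantons bubble off $A$. Moreover, the energies $\YM_g(D_j)$ are pairwise distinct.
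\end{theorem}

\noindent Taubes \cite{T84} proved that, for any metric, the $SU(2)$-bundles with large second Chern number carry anti-instantons. These are small perturbations of superpositions of concentrated standard ones, so they are full. By the generic metrics theorem of Freed--Uhlenbeck \cite{FU} (see also \cite[Section 4.3]{DK}), there is a dense set of metrics for which all full anti-instantons are regular. Theorem \ref{th:main} therefore gives the following.

\begin{corollary}\label{cor:main}
On every closed, connected, oriented four-manifold, there is a $C^0$-dense set of smooth metrics for which instantons bubble off an irreducible anti-instanton along a sequence of $SU(2)$ Yang--Mills connections with pairwise distinct energies.
\end{corollary}

\noindent On $\mathbb S^4$, the standard anti-instanton gives six bubbles, for metrics as close as we like to the round one. On $\mathbb{CP}^2$, the Levi-Civita connection of the Fubini--Study metric on $\Lambda^-$ is a full regular $SO(3)$ anti-instanton with $H^1=0$, and we get a single bubble.

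\medskip\noindent For the metrics of Corollary \ref{cor:main}, the critical values of $\YM_g$ on one bundle have an accumulation point. This cannot happen in dimensions two and three (R\aa de \cite{Rade}). In dimension four, discreteness for all smooth metrics is stated in Theorem 1 of the preprint \cite{Feehan}; the corollary shows that this statement fails on each closed oriented four-manifold. Our construction uses infinitely many cut-off functions, and it says nothing about real-analytic metrics.

\medskip\noindent Several of our tools are classical. The interaction between a bubble and the curvature of the background is that of Taubes \cite{T88}. The description of a conformal structure by a connection is due to Urbantke \cite{Urb}; see Fine--Panov \cite{FP}. For scalar curvature equations, small localized perturbations are used to create extrema of a reduced energy by Ambrosetti--Malchiodi \cite{AM}, Brendle \cite{Bre} and Robert--V\'etois \cite{RV}, and infinitely many of them are superposed in \cite{AM,Bre}. In our setting, a localized perturbation of the metric changes the anti-instanton everywhere, which destroys the balancing conditions needed at the later stages. For this reason we perturb the connection, and let it determine the metric.

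\section{Proofs}

We prove Theorem \ref{th:main} by a Lyapunov--Schmidt reduction in which the background connection is a parameter. We identify $\su$ with $\operatorname{Im}\mathbb H$, with $|\xi|^2=2\xi\bar\xi$, and $\rr^4$ with $\mathbb H$. The $L^2$ product is denoted by $(\cdot,\cdot)$, and $E$ is the adjoint bundle of $P_0$. We regard an $E$-valued $2$-form $\omega$ as a linear map $\Lambda^2\to E$, with restrictions $\omega^\pm$ to $\Lambda^\pm$. On $\rr^4$, we let
$$\Omega:=\tfrac12\,d\bar y\wedge dy .$$
This form is anti-self-dual, and $\Omega/2:\Lambda^-\to\su$ is an isometry, by which we orient $\Lambda^-$. All anti-instantons on $P_0$ have the same energy $\mathcal E_0$, whatever the metric. We let $\mathcal E:=\mathcal E_0+8\pi^2N$. Note that $E$ has no nonzero parallel section for a full connection.

\subsection{Connections as parameters}

A conformal structure on $M$ is the same as a rank three subbundle $\Lambda^-\subset\Lambda^2$ on which the wedge product is negative definite \cite[Section 1.1]{DK}. Let $A$ be an anti-instanton for $g$, and let $\mathcal O$ be the open set where $F_A:\Lambda^-\to E$ is invertible. A \emph{modification} of $A$ is a smooth connection $A'$, equal to $A$ outside a compact subset of $\mathcal O$, such that the components of $F_{A'}$ span a negative definite three-plane at each point of $\mathcal O$. We let $g_{A'}$ be the metric with volume form $dv_g$ which has this plane as $\Lambda^-$ on $\mathcal O$ and equals $g$ elsewhere. Then $g_{A'}$ is smooth, and $A'$ is an anti-instanton for $g_{A'}$. With $\pm$ referring to $g$, a form $\omega$ is anti-self-dual for $g_{A'}$ if and only if
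\begin{equation}\label{eq:kappa}
\omega^+=\omega^-\kappa,\quad\hbox{where }\kappa:=(F^-_{A'})^{-1}F^+_{A'}\hbox{ on }\mathcal O\hbox{ and }\kappa:=0\hbox{ elsewhere.}
\end{equation}

Let $x\in\mathcal O$ be a point where the singular values of $F_A(x)$ satisfy $\mu_1>\mu_2\geq\mu_3$. We write $F_A(x)=HU$, with $H$ symmetric positive and $U$ an isometry of determinant $\nu=\pm1$. With $\Pi$ the orthogonal projection on the first eigenline of $H$, we define
$$R_A(x):=\nu(2\Pi-1)U,\qquad m_A(x):=\tr\big(F_A(x)R_A(x)^T\big)=\nu(\mu_1-\mu_2-\mu_3),$$
and
$$n_{A,x}(b):=\tr\big(d_Ab(x)\,R_A(x)^T\big)\quad\hbox{for }b\in\ker d_A^+ .$$
Since $F_AR_A^T$ is symmetric, $n_{A,x}$ vanishes on $\operatorname{im}d_A$. It is thus a linear form on $H^1_A$.

\begin{lemma}\label{lem:alg}
{\rm (i)} $R_A(x)$ is a nondegenerate critical point of $R\mapsto\tr(F_A(x)R^T)$ on the set of orientation-preserving isometries $\Lambda^-_x\to E_x$.

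{\rm (ii)} There exist an $E$-valued $1$-form $\eta$ and coordinates $y$ centered at $x$ such that, for functions $f$ small in $C^1$, we have $m_{A+f\eta}=\mathcal H(y,f,df)$ near $x$, where $\mathcal H(y,f,p)$ is smooth and $\mathcal H(0,0,p)=m_A(x)+p_1+O(|p|^2)$.
\end{lemma}

\begin{proof}
The matrix $F_AR_A^T$ is symmetric, with eigenvalues $\nu\mu_1$, $-\nu\mu_2$, $-\nu\mu_3$. Hence $R_A(x)$ is critical. The eigenvalues of the Hessian are proportional to the pairwise sums of these three numbers, which do not vanish. This proves (i). Next, $m_A(x)$ is a smooth function of $F_A(x)\in\Lambda^2_x\otimes E_x$ with nonzero differential, as one sees by varying $\mu_1$. So its derivative is nonzero in some direction $\alpha\wedge\eta(x)$, with $\alpha$ a covector. Since $F_{A+f\eta}=F_A+df\wedge\eta+fd_A\eta+\frac12f^2[\eta\wedge\eta]$, (ii) follows after a linear change of coordinates.
\end{proof}

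\subsection{The finite-dimensional reduction}\label{sec:red}

We fix a full regular anti-instanton $A_*$ and a compact set $K\subset\mathcal O$. We consider modifications $A$ of $A_*$ with $A=A_*$ outside $K$, and give them the $C^\infty$ topology. For $A$ close to $A_*$, the implicit function theorem gives anti-instantons $A_\tau$ for $g_A$, with $\tau\in\rr^{N-1}$ small, such that $A_\tau=A$ when $\tau=0$ and the derivatives $\partial_\tau A_\tau$ form a basis of $H^1_{A_\tau}$. They depend smoothly on $(A,\tau)$. Our parameters are a scale $\lambda>0$ and
$$\theta=\big(\tau,(x_i)_i,(R_i)_i,(w_i)_i\big).$$
Here $x_1,\dots,x_N$ are distinct points, $w_i>0$, $\sum_iw_i=1$, and $R_i:\Lambda^-_{x_i}\to E_{x_i}$ are orientation-preserving isometries for $g_A$. Using Gram--Schmidt frames, we view $R_i$ as an element of $SO(3)$. We let $\lambda_i:=\lambda\sqrt{w_i}$ and
$$G_A(\theta):=\sum_{i=1}^Nw_i\tr\big(F_{A_\tau}(x_i)R_i^T\big).$$

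We fix a value $\theta_*$ with $\tau=0$. To $(A,\theta)$ we attach the normal coordinates of $g_A$ at $x_i$, and the radial trivialization for $A_\tau$ in which $R_i$ becomes $\Omega/2$. Those attached to $(A_*,\theta_*)$ give $N$ disjoint \emph{fixed charts} $\{r:=|y|<3r_0\}$. For $(A,\theta)$ close to $(A_*,\theta_*)$, a cut-off construction gives an automorphism $\Phi_\theta$ of $P_0$ which sends the fixed charts and trivializations to those attached to $(A,\theta)$. It depends smoothly on $(A,\theta)$, and it covers a diffeomorphism of $M$ which depends only on $A$ and $(x_i)_i$. We let $(g_\theta,A_\theta):=\Phi_\theta^*(g_A,A_\tau)$. In each fixed chart,
\begin{equation}\label{eq:normal}
g_\theta=|dy|^2+O(r^2)\quad\hbox{and}\quad A_\theta=\tfrac12\,\iota_yF_{A_\theta}(0)+O(r^2).
\end{equation}

The standard instanton of scale $s$, in the singular gauge, is
$$I_s:=\frac{s^2\,\iota_y\Omega}{r^2(s^2+r^2)}.$$
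The gauge transformation $y/|y|$ makes it smooth at the origin, with curvature $s^2(s^2+r^2)^{-2}dy\wedge d\bar y$. We let $P$ be the bundle obtained from $P_0$ by inserting this transition function in each fixed chart. Up to isomorphism, $P$ depends only on $P_0$ and $N$. We let $\chi\in C^\infty(\rr,[0,1])$ be equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. In the charts we set $\chi_0:=\chi(r/r_0)$ and $\beta:=1-\chi(r/\lambda)$, and we extend $\beta$ by $1$. We define a smooth connection $B$ on $P$ by
$$B:=\beta A_\theta+\chi_0I_{\lambda_i}\ \hbox{ in the $i$-th chart},\qquad B:=A_\theta\ \hbox{ elsewhere.}$$
For $1$-forms with values in $\operatorname{ad}P$, we let $\|a\|:=\|\nabla_Ba\|_2+\|a\|_2$. By the Kato and Sobolev inequalities, $\|a\|_4=O(\|a\|)$.

\begin{proposition}\label{prop:red}
There exist neighborhoods $\mathcal U$ of $A_*$ and $\Theta$ of $\theta_*$, a number $\lambda_0>0$, and a function $\Gamma_A(\theta,\lambda)$ on $\mathcal U\times\Theta\times(0,\lambda_0)$ such that:
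\begin{itemize}
\item[(a)] $\Gamma$ and its derivatives in $\theta$ are continuous, and $\Gamma$ is smooth when $A$ is restricted to a finite-dimensional affine subspace;
\item[(b)] $\Gamma_A(\cdot,\lambda)=\mathcal E-8\pi^2\lambda^2G_A+O(\lambda^{9/4})$ in $C^2(\Theta)$;
\item[(c)] if $(\theta,\lambda)$ is a critical point of $\Gamma_A$, then there is a smooth solution $D=B+a$ to \eqref{eq:YM} for $g_\theta$, with energy $\Gamma_A(\theta,\lambda)$ and $\|a\|=O(\lambda^{3/2})$. It satisfies
\begin{equation}\label{eq:FD}
\|F_D^--F_{A_\theta}\|_2+\Big\|F_D^+-\sum_i\chi_0F_{I_{\lambda_i}}\Big\|_2=O(\lambda^{3/2}).
\end{equation}
\end{itemize}
The estimates are uniform in $A$, $\theta$ and $\lambda$.
\end{proposition}

\begin{proof}
We write $g,A$ for $g_\theta,A_\theta$, and $I$ for $I_{\lambda_i}$ in the $i$-th chart. We shrink $\mathcal U$, $\Theta$ and $\lambda_0$ when needed.

\smallskip\noindent\emph{Step 1: the error.} Let $\varpi:=\lambda^2/(\lambda^2+r^2)$ in the charts and $\varpi:=0$ elsewhere. We have
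$$r|I|+r^2|\nabla I|+r^2|F_I|+r^3|\nabla_IF_I|=O(\varpi),$$
and $\nabla^k(\beta A)=O(r^{1-k})$ for $k\leq2$. Also $\varpi\geq1/5$ where $\beta\neq1$. We expand $F_B=F_{\beta A}+F_{\chi_0I}+[\beta A\wedge\chi_0I]$. We use \eqref{eq:normal}, and the fact that $A$ is an anti-instanton for $g$ while $I$ is an instanton for $|dy|^2$. This gives
\begin{equation}\label{eq:FB}
F_B^-=F_A+O(\varpi),\quad F_B^+=\chi_0F_I+O(\varpi),\quad d_B^*F_B=O(\varpi/r).
\end{equation}
Moreover $\|\varpi\|_2+\|\varpi/r\|_{4/3}=O(\lambda^2|\ln\lambda|)=O(\lambda^{3/2})$.

\smallskip\noindent\emph{Step 2: the energy of $B$.} Let $\rho:=\sqrt\lambda$. We count the contribution of one chart; the contributions add. Let
$$\cs(\alpha):=\int_{\{r=\rho\}}\langle\alpha\wedge d\alpha\rangle+\tfrac13\langle\alpha\wedge[\alpha\wedge\alpha]\rangle .$$
By Stokes' formula, $\cs(A)=-\int_{\{r<\rho\}}|F_A|^2dv_g$ and $\cs(I)=-\int_{\{r>\rho\}}|F_I|^2dy$, the last integral being over $\rr^4$. We write the energy density as $\langle F_B\wedge F_B\rangle+2|F_B^-|^2dv_g$ in $\{r<\rho\}$, and as $-\langle F_B\wedge F_B\rangle+2|F_B^+|^2dv_g$ outside. The two wedge terms integrate to $8\pi^2+\cs(B)$ and $\mathcal E_0+\cs(B)$. By \eqref{eq:FB}, the two other terms integrate to $-2\cs(A)+O(\lambda^3)$ and $-2\cs(I)+O(\lambda^3)$. On $\{r=\rho\}$ we have $B=A+I$ and $|A|+|I|=O(\rho)$, so that
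\begin{align*}
2\big(\cs(B)-\cs(A)-\cs(I)\big)&=4\int_{\{r=\rho\}}\langle A\wedge dI\rangle+O(\lambda^3)\\
&=\frac{8\lambda_i^2}{\rho^4}\int_{\{r<\rho\}}\langle F_A(0)\wedge\Omega\rangle+O(\lambda^{5/2})\\
&=-4\pi^2\lambda_i^2\langle F_A(0),\Omega\rangle+O(\lambda^{5/2}).
\end{align*}
Since $\Omega$ corresponds to $2R_i$, we get
\begin{equation}\label{eq:energy}
\YM_g(B)=\mathcal E-8\pi^2\lambda^2G(\theta)+O(\lambda^{5/2}).
\end{equation}

\smallskip\noindent\emph{Step 3: the approximate kernel.} Let $f_s:=r^2/(s^2+r^2)$. On $\rr^4$, the forms
$$J_v:=s\,\iota_vF_{I_s}\ \ (v\in\rr^4),\qquad J_\xi:=d_{I_s}(f_s\xi)\ \ (\xi\in\su),\qquad J_0:=s\,\partial_sI_s$$
are smooth in the regular gauge and solve $d_{I_s}^*J=0$, $d_{I_s}^-J=0$. They satisfy $|J|+(s+r)|\nabla_{I_s}J|=O(s^2(s+r)^{-3})$. They span a space of dimension $8$: the $J_v$ are odd under $y\mapsto-y$, the others are even, and $J_\xi$ has a radial component while $J_0$ has none. There is no other solution in $L^4(\rr^4)$. Indeed, the system amounts to two copies of the Dirac equation twisted by the adjoint bundle. A solution in $L^4$ is $o(1/r)$ at infinity, so it gives harmonic spinors on $\mathbb S^4$ with a removable singularity. The index and vanishing theorems of \cite{AHS} then give the dimension $2\times4$.

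We let $(e_k)_k$ be the following $8N+N-1$ forms: the $\lambda^{-1}\chi_0J$ in the $i$-th chart, with $s=\lambda_i$ and $J$ in a basis as above, and the $\beta b$, with $b$ in a basis of $\ker d_A^+\cap\ker d_A^*$ depending continuously on $(g,A)$. As in Step 1,
\begin{equation}\label{eq:ek}
\|e_k\|_2=O(1)\quad\hbox{and}\quad\|d_B^*e_k\|_{4/3}=O(\lambda).
\end{equation}
We let $Z_k:=\chi(r/\lambda)e_k$ for forms of the first kind and $Z_k:=e_k$ for those of the second kind, all computed at $(A_*,\theta_*)$. The matrix $((Z_k,e_l))_{k,l}$ is close to a fixed block diagonal matrix with positive definite blocks, so it is uniformly invertible. We let $X_\lambda$ be the space of $a$ with $\|a\|<\infty$ that are orthogonal to all $Z_k$ in $L^2(g_{A_*})$. It depends on $\lambda$ only.

\smallskip\noindent\emph{Step 4: coercivity.} We define
$$\mathcal J(a):=\YM_g(B+a)+\|d_B^*a\|_2^2 .$$
This is a polynomial of degree four in $a$, whose coefficients are uniformly bounded multilinear forms. By the Weitzenb\"ock formula, its quadratic part is
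$$Q_B(a)=\|\nabla_Ba\|_2^2+\int_M\big(\operatorname{Ric}_g(a,a)+\langle\mathcal F_Ba,a\rangle\big)dv_g,$$
where $\mathcal F_B$ is linear in $F_B$. We claim that, for some uniform $c_0>0$,
\begin{equation}\label{eq:coer}
Q_B(a)\geq c_0\|a\|^2\ \hbox{ on }X_\lambda,\qquad\|d_Bu\|_2\geq c_0\|u\|_4\ \hbox{ on }\Omega^0(\operatorname{ad}P).
\end{equation}
If the first inequality fails, there are data converging to $(A_*,\theta_*)$, scales $\lambda_n\to0$, and $a_n\in X_{\lambda_n}$ with $\|a_n\|=1$ and $Q_B(a_n)\leq o(1)$. Along a subsequence, $a_n$ converges weakly, away from the centers, to a form $a_\infty$ of class $W^{1,2}$ on $M$. Its dilations by $\lambda_n$ in the $i$-th chart converge weakly to a form $a^i$ on $\rr^4$, with $a^i\in L^4$ and $\nabla_Ia^i\in L^2$. By \eqref{eq:FB}, the $L^2$ norm of $F_B$ on $\{L\lambda_n<r<1/L\}$ is uniformly small for large $L$. By Rellich's theorem, the zero order terms of $Q_B(a_n)$ thus converge to the sum of those of the limits. Lower semicontinuity gives $Q_{A_*}(a_\infty)+\sum_iQ_I(a^i)\leq0$. On the other hand,
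$$Q_{A_*}(a)=2\|d_{A_*}^+a\|_2^2+\|d_{A_*}^*a\|_2^2\quad\hbox{and}\quad Q_I(a)=2\|d_I^-a\|_2^2+\|d_I^*a\|_2^2 .$$
By Step 3 and the orthogonality conditions, all the limits vanish. Then $\|a_n\|\to0$, a contradiction. If the second inequality fails, we take $u_n$ with $\|u_n\|_4=1$ and $\|d_Bu_n\|_2\to0$. A subsequence converges in $L^2$ to a parallel section for $A_*$, which is zero. This contradicts the Kato and Sobolev inequalities.

\smallskip\noindent\emph{Step 5: proof of {\rm(a)} and {\rm(b)}.} By Step 1, the linear part of $\mathcal J$ has norm $O(\lambda^{3/2})$. By \eqref{eq:coer} and the contraction principle, $\mathcal J|_{X_\lambda}$ has a unique critical point $a$ in a small ball of fixed radius, and $\|a\|=O(\lambda^{3/2})$. We set $\Gamma:=\mathcal J(a)=\YM_g(B)+O(\lambda^3)$ and $D:=B+a$. The implicit function theorem gives (a), and \eqref{eq:FB} gives \eqref{eq:FD}.

Since \eqref{eq:normal} holds for all $\theta$, the derivatives of $A$ in $\theta$ are $O(r)$ in the charts. Hence the derivatives of $B$ in $\theta$, of orders $1$ to $20$, are bounded for $\|\cdot\|$ uniformly in $\lambda$. So are the derivatives of the coefficients of $\mathcal J$ and, by \eqref{eq:coer}, those of $a$ and $\Gamma$. The function $\Gamma-\mathcal E+8\pi^2\lambda^2G$ is thus $O(1)$ in $C^{20}(\Theta)$, and by \eqref{eq:energy} it is $O(\lambda^{5/2})$ in $C^0(\Theta)$. By interpolation it is $O(\lambda^{9/4})$ in $C^2(\Theta)$.

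\smallskip\noindent\emph{Step 6: proof of {\rm(c)}.} Let $W:=d_D^*F_D$ and $u:=d_B^*a$. There are real numbers $c=(c_k)_k$ such that
\begin{equation}\label{eq:mult}
W+d_Bu=\sum_kc_kZ_k',
\end{equation}
where $Z'_k$ represents in $L^2(g)$ the $L^2(g_{A_*})$ product with $Z_k$. This equation has the form $\Delta a+V_1\nabla a+V_2a\in C^\infty$, with $V_1\in L^4$ and $V_2\in L^2$. Working on small balls gives $a\in W^{2,q}$ for all $q<2$, and then $a$ is smooth by bootstrap. Since $d_D^*W=0$, we may test \eqref{eq:mult} with $d_Du=d_Bu+[a,u]$ and use \eqref{eq:coer} to get
\begin{equation}\label{eq:W}
\|u\|_4+\|d_Bu\|_2+\|W\|_2=O(|c|).
\end{equation}
We now assume that $(\theta,\lambda)$ is critical, and we claim that
\begin{equation}\label{eq:claim}
(W,e_k)=O(\lambda^{1/2}|c|)\ \hbox{ for all }k.
\end{equation}
Granting this, we test \eqref{eq:mult} with the $e_k$ and use \eqref{eq:ek}. We find $|c|=O(\lambda^{1/2}|c|)$. Hence $c=0$, then $W=0$ and $u=0$, and (c) follows.

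Let a dot denote the derivative in a direction of the parameters. For the direction $\lambda_i\partial/\partial\lambda_i$, we have $\dot B=\chi_0J_0+O(\lambda^3)$ in $L^2$, and $\|\dot B\|_4+\|\dot Z_k\|_2=O(1)$. By \eqref{eq:W}, the variations of the gauge-fixing term and of the constraints contribute $O(|c|\,\|a\|)$ to $\dot\Gamma$. Thus $(W,\chi_0J_0)=O(\lambda^{3/2}|c|)$, as required.

For a direction in $(\tau,(x_i)_i,(R_i)_i)$, we have
$$\dot g=L_Vg,\qquad\dot A=b+\iota_VF_A+d_A\sigma,\qquad\dot B=\beta\dot A .$$
Here $b\in\ker d_A^+\cap\ker d_A^*$, the vector field $V$ and the section $\sigma$ of $E$ are bounded in $C^1$. By diffeomorphism invariance, the derivative of $\YM_g(D)$ with respect to $g$ in the direction $L_Vg$ is $-2(W,\iota_VF_D)$. Let $\varphi:=\chi_0(1-f_{\lambda_i})$ in the $i$-th chart and $\varphi:=0$ elsewhere, so that $(1-\varphi)\sigma$ is a Lipschitz section of $\operatorname{ad}P$. From $\dot\Gamma=0$ and $d_D^*W=0$ we obtain $(W,Y)=O(\lambda^{3/2}|c|)$, where
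\begin{align*}
Y&:=\dot B-\iota_VF_D-d_D\big((1-\varphi)\sigma\big)\\
&\phantom{:}=b+(\beta-1)\dot A-\iota_V(F_D-F_A)+d_A(\varphi\sigma)-(1-\varphi)[D-A,\sigma]\\
&\phantom{:}=b-\sum_{\rm charts}\chi_0\big(\iota_VF_I+J_{\sigma(0)}\big)+O(\lambda^{3/2})\quad\hbox{in }L^2.
\end{align*}
When only $R_i$ varies, $b$ and $V$ vanish, and $\sigma(0)$ is arbitrary in the $i$-th chart and zero in the others. This gives \eqref{eq:claim} for the $J_\xi$. When only $x_i$ varies, $Y=-\lambda_i^{-1}\chi_0J_{V(0)}+O(\lambda)$ in $L^2$, with $V(0)$ arbitrary. When only $\tau$ varies, $Y=\beta b+O(\lambda)$ in $L^2$, with $b$ arbitrary. This proves \eqref{eq:claim}.
\end{proof}

\subsection{A balanced background}

By Proposition \ref{prop:red}(b), we need critical points of $G_A$ with critical value zero. We say that $N$ vectors of a space of dimension $N-1$ are \emph{balanced} if they are the vertices of a simplex with the origin in its interior. This is an open condition, which is void for $N=1$.

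\begin{proposition}\label{prop:base}
Arbitrarily close to $g_0$ in $C^0$, there is a smooth metric with a regular anti-instanton $A$ on $P_0$, and there are disjoint closed balls $U_1,\dots,U_N\subset\mathcal O$, such that $m_A$ is defined and vanishes on each $U_i$, and $n_{A,x_1},\dots,n_{A,x_N}$ are balanced for all $x_i\in U_i$.
\end{proposition}

By the index theorem, $\dim H^1_A=N-1$ for all full regular anti-instantons on $P_0$. For $b\in\ker d_A^+$, we define the section $h_b$ of $\operatorname{End}E$ over $\mathcal O$ by $d_Ab=h_bF_A$. We need two lemmas.

\begin{lemma}\label{lem:surgery}
Let $A$ be a full regular anti-instanton for $g$, let $z_1,\dots,z_l\in\mathcal O$ be distinct, let $L_i\in GL^+(E_{z_i})$, and let $\eps>0$. For small $\rho>0$, there are regular modifications $A_\rho$ of $A$ such that $\|g_{A_\rho}-g\|_{C^0}<\eps$ and $F_{A_\rho}(z_i)=L_iF_A(z_i)$. Moreover, there are linear maps $b\mapsto b_\rho$ from $\ker d_A^+\cap\ker d_A^*$ to $\ker d_{A_\rho}^+$, inducing isomorphisms onto $H^1_{A_\rho}$, such that $h_{b_\rho}(z_i)\to h_b(z_i)$ as $\rho\to0$.
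\end{lemma}

\begin{proof}
We describe the construction at one point $z$, in normal coordinates and radial gauge. Let $F_0:=F_A(z)$, and let $(L^t)_{0\leq t\leq1}$ be a smooth path in $GL^+(E_z)$ from the identity to the prescribed map. Given $\delta>0$, let $\zeta_\delta:\rr^4\to[0,1]$ be smooth, supported in the unit ball, equal to $1$ near $0$, and such that $r|d\zeta_\delta|\leq\delta$. For $\rho<\delta$, we set $L(y):=L^{\zeta_\delta(y/\rho)}$ and
$$A_\rho:=A+\tfrac12(L(y)-1)\iota_yF_0 .$$
Then $F_{A_\rho}(z)=L^1F_0$, $A_\rho-A=O(\rho)$, and $F_{A_\rho}=L(y)F_0+O(\delta)$ on $\{r<\delta\}$. The components of $L(y)F_0$ span the same plane as those of $F_0$. So, for $\delta$ small, $A_\rho$ is a modification of $A$. The map $\kappa_\rho$ in \eqref{eq:kappa} is $O(\delta)$ and is supported in $\{r\leq\rho\}$.

We fix $p>4$, let $\pi$ be the orthogonal projection on $\ker d_A^+\cap\ker d_A^*$, and consider, with $\pm$ referring to $g$,
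$$\mathcal D_\rho b:=\big(d_A^*b,\ (d_{A_\rho}b)^+-(d_{A_\rho}b)^-\kappa_\rho,\ \pi b\big).$$
As an operator from $W^{1,p}$ to $L^p\times L^p\times\operatorname{im}\pi$, it is within $O(\delta)$ of the isomorphism $(d_A^*,d_A^+,\pi)$, and it converges strongly to this isomorphism as $\rho\to0$. We fix $\delta$ small. Then $A_\rho$ is regular, and the smooth forms $b_\rho:=\mathcal D_\rho^{-1}(0,0,b)$ converge to $b$ in $W^{1,p}$. Since $d_A^*d_{A_\rho}$ is invertible, each class in $H^1_{A_\rho}$ contains exactly one of them.

Let $h:=h_{b_\rho}$. Then $h\to h_b$ in $L^p(\{r<\delta\})$. The Bianchi identity gives $d_{A_\rho}h\wedge F_{A_\rho}=[F_{A_\rho}\wedge b_\rho]$. Let $k:=\chi(3r/\delta)h-h(0)$ on $\rr^4$. Then $dk\wedge F_{A_\rho}$ is bounded in $L^p$ as $\rho\to0$. Since $k(0)=0$ and $p>4$, Hardy's inequality gives $\|k/r\|_p\leq C\|\nabla k\|_p$. The form $kLF_0$ is anti-self-dual for $|dy|^2$ and constant outside a compact set, so the Calder\'on--Zygmund inequality gives $\|\nabla(kL)\|_p\leq C\|d(kLF_0)\|_p$. As $|\nabla L|\leq C\delta/r$, we deduce that
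$$\|\nabla k\|_p\leq C\|dk\wedge F_{A_\rho}\|_p+C\delta\|\nabla k\|_p,$$
with $C$ independent of $\delta$ and $\rho$. For $\delta$ small, $h$ is therefore bounded in $W^{1,p}$ near $z$, and it converges uniformly there.
\end{proof}

\begin{lemma}\label{lem:span}
Arbitrarily close to $g_0$ in $C^0$, there is a smooth metric with a full regular anti-instanton $A$ on $P_0$ having the following property. If $b\in\ker d_A^+\cap\ker d_A^*$ and the trace-free symmetric part of $h_b$ vanishes on a nonempty open subset of $\mathcal O$, then $b=0$.
\end{lemma}

\begin{proof}
We first study, on an open subset of $\mathcal O$, the equation
\begin{equation}\label{eq:scalar}
d_A\alpha=fF_A ,
\end{equation}
for an $E$-valued $1$-form $\alpha$ and a function $f$. It implies $[F_A\wedge\alpha]=df\wedge F_A$. At a given point, in a suitable orthonormal basis of $E$, the components of $F_A$ are $F^a=\mu_a\Sigma^a$ up to a common constant, where the $\Sigma^a$ are the K\"ahler forms of a quaternionic triple $(\mathbf J_a)$. Below, $\{a,b,c\}=\{1,2,3\}$, and $\simeq$ means equality up to a nonzero constant factor, which is the same for the three diagonal terms. Writing $\alpha^a=\mathbf J_a\alpha_a$, the last equation becomes $\mu_b\alpha_c+\mu_c\alpha_b\simeq\mu_a\,df$. This system has determinant $2\mu_1\mu_2\mu_3\neq0$. With $q_a:=\mu_a^2$ and $q:=q_1+q_2+q_3$, its solution is
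\begin{equation}\label{eq:alpha}
\alpha^a\simeq\frac{q-2q_a}{\mu_b\mu_c}\,\mathbf J_a\,df .
\end{equation}
The $3$-forms $X^{ab}:=F^a\wedge\alpha^b$ are then
$$X^{aa}\simeq\frac{q_a(q-2q_a)}{\mu_1\mu_2\mu_3}*df,\qquad X^{ab}\simeq\Big(1+\frac{q_a-q_b}{q_c}\Big)F^c\wedge df ,$$
and \eqref{eq:scalar} gives $(d_AX)^{ab}=fF^a\wedge F^b$. The second derivatives of $f$ enter only through $\Delta f$. At each point we thus have a linear system for $(f,df,\Delta f)$, whose coefficients depend continuously on the $2$-jet of $A$.

Consider a point $z$ with coordinates $(t,y_1,y_2,y_3)$ centered at $z$, where $A(z)=0$ and, up to a common constant and to $O(r^2)$,
\begin{equation}\label{eq:model}
\begin{gathered}
F^1=2(dt\wedge dy_1-dy_2\wedge dy_3),\qquad F^2=(1+t)\,dt\wedge dy_2-dy_3\wedge dy_1,\\
F^3=(1-t)\,dt\wedge dy_3-dy_1\wedge dy_2 .
\end{gathered}
\end{equation}
These forms are closed, $F^a\wedge F^b=0$ for $a\neq b$, and $(q_1,q_2,q_3)$ is proportional to $(4,1+t,1-t)$. Each $(q_a-q_b)/q_c$ has a nonzero derivative at $t=0$, so the off-diagonal equations give $\partial f/\partial y_c(z)=0$. After division by the coefficient of $\Delta f$, the diagonal equations at $z$ read
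$$(\Delta f+c_1\partial_tf)\,(1,1,1)+c_2\,\partial_tf\,\big(0,\tfrac12,-\tfrac12\big)+c_3f\,\big(-\tfrac12,\tfrac14,\tfrac14\big)=0,$$
with $c_2c_3\neq0$. The system is therefore injective at $z$. It remains injective near $z$, for all connections close to $A$ in $C^2$. For these connections, \eqref{eq:scalar} forces $f=0$ near $z$.

We now start from $(g_0,A_0)$. By Lemma \ref{lem:surgery}, we may assume that the singular values of the curvature at some point $z$ are $2,1,1$. In a radial gauge, the linear Taylor term of the curvature is closed. So we obtain \eqref{eq:model} by adding a $1$-form with quadratic coefficients, cut off in a small ball. This change is small in $C^1$. It is thus small in $C^0$ for the metric, and it preserves regularity, as in the proof of Lemma \ref{lem:surgery}. Finally we approximate the metric in $C^\infty$ by a real-analytic one. By regularity there is a nearby full regular anti-instanton $A$. It is analytic in local Coulomb gauges, and so are the elements of $\ker d_A^+\cap\ker d_A^*$.

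Let $b$ be as in the statement. Since $(\det F_A)h_b$ is analytic on $M$, the trace-free symmetric part of $h_b$ vanishes on all of $\mathcal O$. Hence $d_Ab=fF_A+[F_A,\phi]$ on $\mathcal O$, where $(\det F_A)f$ and $(\det F_A)\phi$ are analytic on $M$. Then $\alpha:=b-d_A\phi$ solves \eqref{eq:scalar}. So $f=0$ near $z$, and thus on $\mathcal O$. By \eqref{eq:alpha}, $b=d_A\phi$ on $\mathcal O$. Any point of $M$ is joined by a short coordinate segment to a point of the dense set $\mathcal O$. Solving the linear differential equation $d_A\phi=b$ along the nearby parallel segments extends $\phi$ analytically across this point. Hence $b=d_A\phi$ on $M$, and $d_A^*b=0$ gives $b=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:base}]
Let $A$ be given by Lemma \ref{lem:span}, and fix an open ball in $\mathcal O$. For $x$ in this ball and a unit vector $v\in E_x$, let $S_v:=3vv^T-1$, and let $n_{x,v}(b):=\tr(h_b(x)S_v)$ for $b\in H^1_A$. As $v$ ranges over an open set, the $S_v$ span the trace-free symmetric matrices. By Lemma \ref{lem:span}, the $n_{x,v}$ span $(H^1_A)^*$ as $(x,v)$ ranges over any nonempty open set. Moreover, their average in $v$ is zero. So finitely many of them have a convex hull with the origin in its interior. Moving these slightly, one after the other, we may assume that their base points are distinct and that any $N-1$ of them are linearly independent. By Carath\'eodory's theorem, $N$ of them, say $n_{z_i,v_i}$, are then balanced. If $N=1$, any $(z_1,v_1)$ will do.

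We write $F_A(z_i)=H_iU_i'$ in polar form, and apply Lemma \ref{lem:surgery} with $L_i:=(1+v_iv_i^T)H_i^{-1}$. The singular values of $F_{A_\rho}(z_i)$ are $2,1,1$, and $F_{A_\rho}R_{A_\rho}^T=\nu S_{v_i}$ at $z_i$, with $\nu$ independent of $i$. Hence $m_{A_\rho}(z_i)=0$ and $n_{A_\rho,z_i}(b_\rho)\to\nu\,n_{z_i,v_i}(b)$. We fix $\rho$ so small that the $n_{A_\rho,z_i}$ are balanced.

Near $z_i$, let $\mathcal H$ and $\eta$ be given by Lemma \ref{lem:alg}(ii) for $A_\rho$. The Cauchy problem $\mathcal H(y,f,df)=0$, $f|_{\{y_1=0\}}=0$ is noncharacteristic. It has a smooth local solution with $f=O(|y|^2)$. We add $\chi(|y|/s)f\eta$ to $A_\rho$. Then $m$ vanishes near $z_i$. As $s\to0$, this perturbation tends to zero in $C^{1,1/2}$. By the Schauder estimates for the operator used in Lemma \ref{lem:surgery}, regularity is preserved and suitable representatives of $H^1$ converge in $C^1$. So the forms $n$ at $z_1,\dots,z_N$ remain balanced for small $s$. It remains to take for $U_i$ a small ball centered at $z_i$.
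\end{proof}

\subsection{Choice of the perturbations}

We let $\bar A$ and $U_1,\dots,U_N$ be given by Proposition \ref{prop:base}, and we let $K:=\bigcup_iU_i$. The smooth connections equal to $\bar A$ outside $K$ form a complete metric space for the $C^\infty$ topology. In this space we fix a small open neighborhood $\mathcal A$ of $\bar A$. Each $A\in\mathcal A$ is then a regular modification of $\bar A$, the metric $g_A$ is as close to $g_0$ in $C^0$ as we wish, and the $n_{A,x_i}$ are defined and balanced for all $x_i\in U_i$.

Given $A\in\mathcal A$, points $z_i\in U_i$ and $\eps>0$, let $M_\eps:=M\setminus\bigcup_iB_\eps(z_i)$. We call \emph{$\eps$-solution for $A$ at $(z_i)_i$} a smooth solution $D$ to \eqref{eq:YM} on $P$ for the metric $g_A$ such that, for some identification of $P$ with $P_0$ over $M_\eps$,
\begin{multline}\label{eq:close}
\|D-A\|_{W^{1,2}(M_\eps)}+\big\||F_D^-|-|F_A|\big\|_{L^2(M)}+\|F_D^+\|_{L^2(M_\eps)}\\
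+\sum_i\Big|\int_{B_\eps(z_i)}|F_D^+|^2dv_{g_A}-8\pi^2\Big|+|\YM_{g_A}(D)-\mathcal E|<\eps,
\end{multline}
and such that $\YM_{g_A}(D)\neq\mathcal E$.

\begin{proposition}\label{prop:step}
Let $A'\in\mathcal A$, and let $O_i\subset U_i$ be open balls, with centers $z_i$, on which $m_{A'}=0$. Let $\mathcal V\subset\mathcal A$ be an open neighborhood of $A'$, and let $\eps>0$ be small. Then there is an open set $\mathcal W\subset\mathcal V$, which contains a connection equal to $A'$ outside $\bigcup_iO_i$, such that every $A\in\mathcal W$ has an $\eps$-solution at $(z_i)_i$.
\end{proposition}

\begin{proof}
All the perturbations below are small in $C^\infty$ and compactly supported in $\bigcup_iO_i$.

\smallskip\noindent\emph{Step 1: reduction to one variable.} We use Lemma \ref{lem:alg}(ii) at each $z_i$. We take $f$ equal, near $z_i$, to a homogeneous cubic with $\partial_1f=|y|^2$, and add to $A'$ a small nonzero multiple of $f\eta$. For the resulting connection $A_*$, each $z_i$ is a nondegenerate critical point of $m_{A_*}$, with value zero. We let $\theta_*$ be given by $\tau=0$, $x_i=z_i$, $R_i=R_{A_*}(z_i)$, and the weights such that $\sum_iw_in_{A_*,z_i}=0$. Then $\theta_*$ is a critical point of $G_{A_*}$, with value zero.

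It is nondegenerate. Indeed, let $\dot\theta$ be in the kernel of the Hessian. The rows corresponding to $w$ say that $n_{A_*,z_i}(\dot\tau)$ does not depend on $i$, so $\dot\tau=0$ by balancing. The rows corresponding to $(x_i,R_i)$ then give $\dot x_i=0$ and $\dot R_i=0$, by Lemma \ref{lem:alg}(i) and the choice of $A_*$. The rows corresponding to $\tau$ give $\sum_i\dot w_in_{A_*,z_i}=0$ with $\sum_i\dot w_i=0$, so $\dot w=0$.

We apply Proposition \ref{prop:red} at $(A_*,\theta_*)$, and shrink $\Theta$, then $\mathcal U\subset\mathcal V$ and $\lambda_0$. For $A\in\mathcal U$, the function $G_A$ has a unique critical point in $\Theta$; we let $\ell(A)$ be its critical value. By (b), $\Gamma_A(\cdot,\lambda)$ also has a unique critical point $\theta(A,\lambda)$ in $\Theta$, and it is nondegenerate. The function
$$\gamma_A(\lambda):=\Gamma_A(\theta(A,\lambda),\lambda)-\mathcal E$$
is continuous in $(A,\lambda)$ and smooth in $\lambda$, and
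\begin{equation}\label{eq:gamma}
\gamma_A(\lambda)=-8\pi^2\lambda^2\big(\ell(A)+o(1)\big)\ \hbox{ as }\lambda\to0.
\end{equation}
By (c), a critical point $\lambda$ of $\gamma_A$ gives, after pushing forward by $\Phi_\theta$, a solution for $g_A$ with energy $\mathcal E+\gamma_A(\lambda)$. This solution satisfies \eqref{eq:close} if $\Theta$ and $\lambda_0$ are small enough. It remains to produce a nonzero critical value of $\gamma_A$.

\smallskip\noindent\emph{Step 2: there are $A_1\in\mathcal U$ and $\lambda_1\in(0,\lambda_0)$ with $\ell(A_1)=0$ and $\gamma_{A_1}(\lambda_1)\neq0$.} If $\gamma_{A_*}\not\equiv0$, we take $A_1=A_*$. Otherwise, every $\lambda\in(0,\lambda_0)$ is critical and gives a solution $D$ for $g_{A_*}$. Let $b$ be an $E$-valued $1$-form with compact support in $O_1\setminus\{z_1\}$. For small $s$ we have $\ell(A_*+sb)=0$, since the connection is unchanged near the $z_i$ and only the weights of the critical point move. It is thus enough to find $\lambda$ and $b$ such that $s\mapsto\gamma_{A_*+sb}(\lambda)$ has a nonzero derivative at $0$.

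Since $W$, $u$ and $c$ vanish in \eqref{eq:mult}, only the variation of the metric contributes to this derivative, and Lie derivatives of the metric contribute nothing. The quantity $\YM-2\|F^+\|_2^2$ does not depend on the metric. By \eqref{eq:kappa}, as in the computation of \cite{FU}, the derivative is therefore
$$-4\big(F_D^+,F_D^-F_{A_*}^{-1}d_{A_*}^+b\big)=-4\big(\psi,d^+_{A_*}b\big),$$
where
$$\psi:=(F_{A_*}^{-1})^T\,T\in\Omega^+(O_1,E)\quad\hbox{and}\quad T:=(F_D^-)^TF_D^+ .$$
The tensor $T$ is gauge invariant and smooth on $M$. Assume that the derivative vanishes for all $b$. Then $d_{A_*}^*\psi=0$ on $O_1\setminus\{z_1\}$, and hence on $O_1$. This equation is overdetermined elliptic for self-dual forms, and its coefficients do not depend on $\lambda$. On a smaller ball centered at $z_1$, we get from \eqref{eq:FD} that
$$\sup|T|\leq C\|T\|_{L^1(O_1)}=O(\lambda^{3/2}).$$
Now consider the annulus $\{\sqrt\lambda<r<2\sqrt\lambda\}$ around the first bubble. It lies in this smaller ball for small $\lambda$, and its volume is of order $\lambda^2$. On it, $F_{A_\theta}$ and the curvature of the standard instanton are bounded, with bounded inverses. By \eqref{eq:FD}, the integral of $|T|$ over the annulus is at least $c\lambda^2-O(\lambda^{5/2})$, with $c>0$. For small $\lambda$, this contradicts the previous bound.

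\smallskip\noindent\emph{Step 3: conclusion.} Let $A_2:=A_1+tf\eta$, where now $f=y_1$ near $z_1$. By Lemma \ref{lem:alg}, the derivative of $\ell(A_2)$ at $t=0$ is the first weight of the critical point of $G_{A_1}$, which is positive. We choose $t$ small, with the sign of $\gamma_{A_1}(\lambda_1)$. Then $\gamma_{A_2}(\lambda_1)$ keeps this sign. By \eqref{eq:gamma}, $\gamma_{A_2}(\lambda_2)$ has the opposite sign for some $\lambda_2<\lambda_1$. We let
$$\mathcal W:=\{A\in\mathcal U\,:\ \gamma_A(\lambda_1)\gamma_A(\lambda_2)<0\}.$$
This set is open and contains $A_2$. For $A\in\mathcal W$, the function $\gamma_A$ tends to $0$ at $0$. So it has a positive maximum or a negative minimum in $(0,\lambda_1)$, according to the sign of $\gamma_A(\lambda_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\xi_i$ be the center of $U_i$. We choose pairwise disjoint open balls $O_{i,j}\subset U_i$, $j\geq1$, whose centers $z_{i,j}$ converge to $\xi_i$, and small numbers $\eps_j\to0$. We let $A^{(0)}:=\bar A$ and $\mathcal V_0:=\mathcal A$.

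Assume that $A^{(j-1)}$ belongs to the open set $\mathcal V_{j-1}$ and equals $\bar A$ outside the balls $O_{i,l}$, $l<j$. Then $m_{A^{(j-1)}}=m_{\bar A}=0$ on each $O_{i,j}$. Proposition \ref{prop:step} gives an open set $\mathcal W_j\subset\mathcal V_{j-1}$, all of whose elements have an $\eps_j$-solution at $(z_{i,j})_i$. It also gives $A^{(j)}\in\mathcal W_j$, equal to $\bar A$ outside the balls $O_{i,l}$, $l\leq j$. We let $\mathcal V_j$ be an open neighborhood of $A^{(j)}$, of diameter less than $2^{-j}$, whose closure is contained in $\mathcal W_j$.

By completeness, $(A^{(j)})_j$ converges in $C^\infty$ to a connection $A$ which belongs to every $\mathcal W_j$. The metric $g:=g_A$ is smooth and close to $g_0$ in $C^0$, and $A$ is a full regular anti-instanton for $g$. For each $j$, there is an $\eps_j$-solution $D_j$ for $A$ at $(z_{i,j})_i$. By \eqref{eq:close}, $(D_j)_j$ converges to $A$ away from $\xi_1,\dots,\xi_N$ up to gauge transformations, and \eqref{eq:bubbling} holds. The energies $\YM_g(D_j)$ converge to $\mathcal E$ and differ from $\mathcal E$, so they are pairwise distinct along a subsequence.
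\end{proof}

\end{document}
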